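\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rd}{\mathrm{d}}

\title[Discrete Shock Profiles of Arbitrary Strength]{Discrete Shock Profiles of Arbitrary Strength in Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Travelling waves of conservative difference schemes are constructed for shocks of hyperbolic systems, with no restriction on the shock strength. The shift that closes one time period of the wave is treated as a free parameter, and a global continuum of solutions is followed from one trivial state to the other. For entropy dissipating schemes with an invariant region this yields a discrete profile for extremal shocks whose speed is rational in mesh units. In particular, every such shock of isentropic gas dynamics has a profile for the Lax--Friedrichs and Godunov schemes. For systems without invariant regions, such as the full Euler equations, a global alternative is proved.
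\end{abstract}

\keywords{Conservation laws, difference schemes, discrete shock profiles, global continuation, relative entropy.\\
{\it Mathematics Subject Classifications (2020)}: 35L65, 35L67, 47H11, 65M06.}

\maketitle

\section{Introduction}

\noindent We are concerned with the way a difference scheme represents a shock wave. Consider a hyperbolic system
\begin{equation}\label{law}
\partial_t u+\partial_x f(u)=0\ ,\qquad u(t,x)\in\R^d\ ,
\end{equation}
and a shock $(u_-,u_+,s)$, that is, a weak solution equal to $u_-$ for $x<st$ and to $u_+$ for $x>st$. One step of a conservative scheme with mesh ratio $\lambda=\Delta t/\Delta x$ maps a sequence $u=(u_j)_{j\in\Z}$ to
\begin{equation}\label{scheme}
(\G u)_j:=u_j-\lambda\big(F_j(u)-F_{j-1}(u)\big)\ ,\qquad F_j(u):=F(u_{j-r+1},\dots,u_{j+r})\ .
\end{equation}
If $\lambda s=p/q$ with integers $p$ and $q\ge1$, then the shock crosses exactly $p$ cells in $q$ steps. The problem is to find a sequence $u$ with
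\begin{align}
&(\G^q u)_{j+p}=u_j\ ,\qquad j\in\Z\ ,\label{P1}\\
&u_j\rightarrow u_\pm\quad\text{as}\quad j\rightarrow\pm\infty\ .\label{P2}
\end{align}
Such a sequence is called a {\it discrete shock profile}. It is the internal structure that the scheme gives to the discontinuity.

For scalar equations and monotone schemes, profiles of any strength were obtained by Jennings \cite{Jennings} by means of the comparison principle. Systems have no such principle, and their existence theory is perturbative. Majda and Ralston \cite{MR} treated weak shocks with rational $\lambda s$, Michelson \cite{Michelson} treated weak shocks for schemes of higher order, and Liu and Yu \cite{LY} treated weak shocks with Diophantine $\lambda s$. Weak profiles of semi-discrete schemes were constructed in \cite{Benzoni,BH}. We refer to \cite{Serre} for a survey. Strong shocks of systems have profiles in some explicit cases, notably steady shocks for Godunov's scheme \cite{BGS}, but to our knowledge their existence has otherwise remained open, even for the Lax--Friedrichs scheme in isentropic gas dynamics. The stability theory for profiles of large amplitude \cite{Godillon,Coeuret} takes existence as a hypothesis. By contrast, strong {\it viscous} profiles, which solve an ordinary differential equation, have long been known \cite{Gilbarg,Mock}.

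We follow a global continuum in an artificial parameter, as in Walker's work \cite{Walker} on age-structured populations. There an unknown state is propagated over one life span and then returned to age zero by a renewal condition. An artificial parameter $n$ is inserted into this condition, a global continuum of positive solutions is followed from the trivial one, and a relation satisfied by all solutions locates the values of $n$. Equation \eqref{P1} has the same form: the life span consists of $q$ time steps, and the renewal is the shift by $p$ cells. We replace $p$ by a real parameter $n$ and consider
\begin{equation}\label{Pn}
u=Q_nu\ ,\qquad Q_n:=\I_n\G^q\ ,
\end{equation}
where $\I_n$ is the shift by $n$ cells, defined by linear interpolation. The positive cone of \cite{Walker} corresponds here to a convex set of states, and the relation for $n$ to two entropy inequalities.\\

In Section \ref{Sec2} we assume that the scheme has an invariant region. On a finite grid, \eqref{Pn} then has a continuum of solutions joining the constant state $u_-$ to the constant state $u_+$. We select a member whose transition starts in the middle of the grid and let the grid grow. In the limit the entropy inequalities force $n=p$, so that the interpolation disappears. This gives profiles for extremal shocks of arbitrary strength (Theorem \ref{T1}), and for all shocks of isentropic gas dynamics with rational $\lambda s$ (Proposition \ref{gas}). No smoothness, monotonicity, or non-resonance condition is imposed on the scheme. For semi-discrete schemes we obtain profiles at every speed (Corollary \ref{semi}). Three ingredients are borrowed from elsewhere. Truncating a travelling wave problem, with unknown speed and a normalization, follows \cite{BNS}. The boundary inequalities of Lemma \ref{L2} are discrete analogues of those of Dubois and LeFloch \cite{DL}. The computation along the shock curve in Lemma \ref{L1} is due to DiPerna \cite{DiPerna} and to Leger and Vasseur \cite{LV}.

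In Section \ref{Sec3} we drop the invariant region and prove an alternative in the spirit of \cite{Rabinowitz,Walker}. Along a family of shocks issuing from a sonic state, either all shocks have profiles, or some profile reaches the boundary of the set of states on which the scheme is assumed to be stable. For the full Euler equations we do not exclude the second possibility. Nor do we construct profiles of fully discrete schemes for irrational $\lambda s$.

\subsection*{General assumptions.}
Let $\Omega\subset\R^d$ be open and convex and $f\in C^2(\Omega,\R^d)$. We assume that \eqref{law} has an entropy $\eta\in C^2(\Omega)$ with $\eta''>0$ and entropy flux $\psi$, that is, $\psi'=\eta'f'$. Then $\eta''f'$ is symmetric and $f'(w)$ has real eigenvalues, the smallest of which is denoted by $\mu_1(w)$. We fix a compact convex set $K\subset\bar\Omega$ such that $f$, $\eta$, and $\psi$ extend continuously to $\Omega\cup K$. This allows $K$ to contain the vacuum. For $a\in\Omega\cup K$, $w\in\Omega$, and $\sigma\in\R$ we put
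\begin{align*}
\eta(a|w)&:=\eta(a)-\eta(w)-\eta'(w)(a-w)\ \ge 0\ ,\\
H_\sigma(a|w)&:=\psi(a)-\psi(w)-\eta'(w)\big(f(a)-f(w)\big)-\sigma\,\eta(a|w)\ .
\end{align*}
The space $K^\Z$ carries the product topology and is thus compact and metrizable. A constant sequence is identified with its value.

Concerning the scheme we assume that there is a numerical entropy flux $\Psi$ such that
\begin{equation}\label{G1}
F,\Psi\ \text{are continuous on}\ K^{2r}\ ,\qquad F(a,\dots,a)=f(a)\ ,\quad \Psi(a,\dots,a)=\psi(a)\ .
\end{equation}
For $u\in K^\Z$ we require that $\G u$ has values in $\Omega\cup K$ and, with $\Psi_j$ defined like $F_j$, that
\begin{equation}\label{G2}
D_j(u):=\eta(u_j)-\eta\big((\G u)_j\big)-\lambda\big(\Psi_j(u)-\Psi_{j-1}(u)\big)\ge 0\ ,\quad j\in\Z\ .
\end{equation}
Finally, the dissipation is supposed to be strict in the sense that
\begin{equation}\label{G3}
u\in K^\Z\ \text{is constant if}\ D_j(u)=0\ \text{for all}\ j\in\Z\ .
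\end{equation}

\section{Discrete Profiles via a Global Continuum}\label{Sec2}

In this section we suppose that $K$ is an invariant region,
\begin{equation}\label{inv}
\G(K^\Z)\subset K^\Z\ ,
\end{equation}
and that $u_\pm\in K\cap\Omega$. We consider shocks of the first family. The last family is reduced to this case by the reflection $x\mapsto-x$. As in \cite{LV}, we assume that there are $C^1$-maps $S:[0,\tau_*)\rightarrow\Omega$ and $\varsigma:[0,\tau_*)\rightarrow\R$ such that
\begin{equation}\label{H1}
\begin{aligned}
&S(0)=u_-\ ,\quad \varsigma(0)=\mu_1(u_-)\ ,\quad f(S)-f(u_-)=\varsigma\,(S-u_-)\ ,\\
&\varsigma\ \text{is strictly decreasing, and}\ \eta(u_-|S(\cdot))\ \text{is strictly increasing}\ .
\end{aligned}
\end{equation}
This curve is to contain all jumps from $u_-$ that are not faster than $\mu_1(u_-)$:
\begin{equation}\label{H2}
\begin{aligned}
&\text{if}\ b\in K\setminus\{u_-\},\ \sigma\le\mu_1(u_-),\ \text{and}\ f(b)-f(u_-)=\sigma(b-u_-),\\
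&\text{then}\ (b,\sigma)=(S(\tau),\varsigma(\tau))\ \text{for some}\ \tau>0\ .
\end{aligned}
\end{equation}
The shock under consideration is any point of the curve,
\begin{equation}\label{H3}
(u_+,s)=(S(\tau_+),\varsigma(\tau_+))\quad\text{for some}\quad\tau_+\in(0,\tau_*)\ .
\end{equation}

\begin{lem}\label{L1}
Suppose \eqref{H1}--\eqref{H3}.
\begin{itemize}
\item[(i)] Let $(b,\sigma)$ be as in \eqref{H2}. Then $H_\sigma(b|u_-)<0$. Moreover, $H_\sigma(b|u_+)<0$ unless $(b,\sigma)=(u_+,s)$.
\item[(ii)] There are $\sigma_1<\mu_1(u_-)$ and $\delta\in(0,|u_+-u_-|)$ such that, for $a\in K$ with $|a-u_-|\le\delta$,
$$
H_\sigma(a|u_+)<0\ \ \text{if}\ \sigma\ge\sigma_1\ ,\qquad H_\sigma(a|u_-)>0\ \ \text{if}\ \sigma\le\sigma_1\ \text{and}\ a\ne u_-\ .
$$
\end{itemize}
\end{lem}

\begin{proof}
Differentiating the jump relation in \eqref{H1} gives $(f'(S)-\varsigma)S'=\varsigma'(S-u_-)$. Hence, for $w\in\Omega$,
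$$
\frac{\rd}{\rd\tau}H_{\varsigma}(S|w)=\varsigma'\Big[\big(\eta'(S)-\eta'(w)\big)(S-u_-)-\eta(S|w)\Big]=\varsigma'\big[\eta(u_-|S)-\eta(u_-|w)\big]\ .
$$
Taking $w=u_-$ shows that $H_\varsigma(S|u_-)<0$ for $\tau>0$. Taking $w=u_+$ shows that $H_\varsigma(S|u_+)$ attains its strict maximum $0$ at $\tau_+$. This proves (i), and $\tau=0$ gives $H_{\mu_1(u_-)}(u_-|u_+)<0$. Choose $\sigma_1<\mu_1(u_-)$ with $H_{\sigma_1}(u_-|u_+)<0$. The function $H_{\sigma_1}(\cdot|u_-)$ vanishes at $u_-$ together with its gradient, and its Hessian $\eta''(u_-)(f'(u_-)-\sigma_1)$ is positive definite there. So (ii) holds for $\sigma=\sigma_1$ if $\delta$ is small, and the rest follows since $H_\sigma$ is nonincreasing in $\sigma$.
\end{proof}

We now fix $q\ge 1$ and put $T:=q\lambda$. For a sequence $y$ and $n\in\R$ let
$$
(\I_ny)_j:=\int_{j+n}^{j+1+n}y_{\lfloor x\rfloor}\,\rd x\ ,\qquad \Sigma_j(n,y):=\int_{j+1}^{j+1+n}y_{\lfloor x\rfloor}\,\rd x\ ,
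$$
so that
\begin{equation}\label{int}
(\I_ny)_j=y_j+\Sigma_j(n,y)-\Sigma_{j-1}(n,y)\ .
\end{equation}
If $n$ is an integer, then $(\I_ny)_j=y_{j+n}$. Since $K$ is convex, $Q_n=\I_n\G^q$ maps $K^\Z$ into itself. For $w\in\Omega$ set
$$
\Psi^w_j(u):=\Psi_j(u)-\psi(w)-\eta'(w)\big(F_j(u)-f(w)\big)\ .
$$
We associate with $Q_n$ the fluxes
\begin{align*}
\FF_j(n,u)&:=\frac1q\sum_{m=0}^{q-1}F_j(\G^mu)-\frac1T\Sigma_j(n,\G^qu)\ ,\\
\HH^w_j(n,u)&:=\frac1q\sum_{m=0}^{q-1}\Psi^w_j(\G^mu)-\frac1T\Sigma_j\big(n,\eta(\G^qu|w)\big)\ .
\end{align*}
They are continuous in $(n,u,w)$ and commute with integer translations. For bounded $n$ they involve only a bounded number of cells around $j$. On constant sequences,
\begin{equation}\label{cons}
\FF_j(n,a)=f(a)-\sigma a\ ,\qquad \HH_j^w(n,a)=H_\sigma(a|w)\ ,\qquad\text{where}\quad\sigma=n/T\ .
\end{equation}
From \eqref{scheme} and \eqref{int} we get
\begin{equation}\label{B1}
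(Q_nu)_j-u_j+T\big(\FF_j(n,u)-\FF_{j-1}(n,u)\big)=0\ .
\end{equation}
The identity in \eqref{G2} is unchanged if $(\eta,\Psi_j)$ is replaced by $(\eta(\cdot|w),\Psi_j^w)$. We sum it over $q$ steps, keep only the dissipation of the first step, and use Jensen's inequality for $\I_n$ together with \eqref{int}. This gives
\begin{equation}\label{B2}
\eta\big((Q_nu)_j|w\big)-\eta(u_j|w)+T\big(\HH^w_j(n,u)-\HH^w_{j-1}(n,u)\big)\le-D_j(u)\ .
\end{equation}

Let $N:=qr+1$. Given an integer $L\geq 1$, we look for $(n,u)\in[-N,N]\times K^\Z$ with
\begin{equation}\label{PL}
u_j=(Q_nu)_j\ \ \text{for}\ |j|\le L\ ,\qquad u_j=u_-\ \ \text{for}\ j<-L\ ,\qquad u_j=u_+\ \ \text{for}\ j>L\ .
\end{equation}
The position of the transition is controlled by
$$
\pi(u):=\max_{j\le0}|u_j-u_-|\ .
$$

\begin{lem}\label{L2}
Let $(n,u)$ solve \eqref{PL}. Then $\FF_j(n,u)$ is independent of $j\in[-L-1,L]$, and
\begin{equation}\label{E}
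\begin{aligned}
T\,\HH_j^{u_-}(n,u)&\le-\sum_{i\le j}D_i(u)\ ,&& j\le L\ ,\\
T\,\HH_j^{u_+}(n,u)&\ge\sum_{i>j}D_i(u)\ ,&& j\ge-L-1\ .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from \eqref{B1}. For $i\le L$ we have $\eta((Q_nu)_i|u_-)\ge\eta(u_i|u_-)$, because either $(Q_nu)_i=u_i$ or $u_i=u_-$. Thus \eqref{B2} gives $T(\HH^{u_-}_i-\HH^{u_-}_{i-1})\le-D_i$. Since $\HH_i^{u_-}=0$ for $i$ far to the left, summation over $i\le j$ yields the first inequality. The second follows in the same way with $w=u_+$ and summation over $i>j$.
\end{proof}

We use Browder's theorem \cite{Browder}: if $C\subset\R^k$ is nonempty, compact, and convex and $\Phi:[a,b]\times C\rightarrow C$ is continuous, then the set $\{(t,x)\,;\,\Phi(t,x)=x\}$ contains a continuum (a compact connected set) meeting both $\{a\}\times C$ and $\{b\}\times C$.

\begin{prop}\label{cont}
Suppose \eqref{inv}. Then \eqref{PL} has a continuum of solutions meeting both $n=-N$ and $n=N$. Every solution with $n=-N$ has $\pi(u)=0$, and every solution with $n=N$ has $\pi(u)=|u_+-u_-|$.
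\end{prop}

\begin{proof}
Problem \eqref{PL} is a fixed point problem in $K^{2L+1}$ depending continuously on $n$, so Browder's theorem applies. The value $(Q_Nu)_j=(\G^qu)_{j+N}$ depends only on the $u_i$ with $i>j$, and $\G$ fixes constants. Hence, if $n=N$, downward induction from $j=L$ gives $u_j=u_+$ for all $j\ge-L$. Likewise, $n=-N$ implies $u_j=u_-$ for all $j\le L$.
\end{proof}

The main step is the passage to the infinite grid. For later use we allow the boundary values to vary.

\begin{prop}\label{limit}
Suppose \eqref{inv}--\eqref{H3} and let $\delta$ be as in Lemma \ref{L1}. Let $L_k\rightarrow\infty$, and let $u^k_\pm\rightarrow u_\pm$ in $K\cap\Omega$. Let $(n_k,u^k)$ solve \eqref{PL} with $L_k$ and $u_\pm^k$ in place of $L$ and $u_\pm$, and let
$$
\max_{j\le0}|u^k_j-u^k_-|=\delta\ .
$$
Then, along a subsequence, $n_k\rightarrow Ts$ and $u^k\rightarrow u$ uniformly on $\Z$. The limit satisfies $Q_{Ts}u=u$, $\pi(u)=\delta$, and \eqref{P2}.
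\end{prop}

\begin{proof}
We may assume that $n_k\rightarrow n=:T\sigma$ and $u^k\rightarrow u$ in $K^\Z$. Then $Q_nu=u$, $\pi(u)\le\delta$, and $\FF_j(n,u)$ is independent of $j\in\Z$. By Fatou's lemma, both inequalities \eqref{E} hold for $u$ and all $j\in\Z$. In particular, $\sum_iD_i(u)<\infty$. Therefore, if $|j_k|\rightarrow\infty$, every limit point of the translates $u_{\cdot+j_k}$ has zero dissipation. By \eqref{G3} it is a constant $a$, and \eqref{cons} and \eqref{E} give
\begin{equation}\label{DLF}
H_\sigma(a|u_-)\le0\le H_\sigma(a|u_+)\ .
\end{equation}

(i) {\it The state on the left.} If $j_k\rightarrow-\infty$, then $|a-u_-|\le\delta$. By Lemma \ref{L1}(ii), the second inequality in \eqref{DLF} gives $\sigma<\sigma_1$, and then the first gives $a=u_-$. Thus
\begin{equation}\label{left}
\sigma<\sigma_1\qquad\text{and}\qquad u_j\rightarrow u_-\quad\text{as}\quad j\rightarrow-\infty\ .
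\end{equation}

(ii) {\it The limit is not constant.} We claim that $u^k_{j_k}\rightarrow u_-$ whenever $j_k\rightarrow-\infty$. For fixed $i,J\in\Z$, Lemma \ref{L2} implies
$$
\limsup_{k\rightarrow\infty}D_{i+j_k}(u^k)\le-T\,\HH_J^{u_-}(n,u)\ .
$$
By \eqref{left}, the right-hand side tends to $0$ as $J\rightarrow-\infty$. Hence every limit point of the translates $u^k_{\cdot+j_k}$ is a constant $a$. It satisfies $|a-u_-|\le\delta$ and, by \eqref{E}, $H_\sigma(a|u_-)\le0$. Since $\sigma<\sigma_1$, we get $a=u_-$, which proves the claim.

It follows that the indices $j\le0$ with $|u^k_j-u_-^k|=\delta$ remain bounded. So $\pi(u)=\delta$. Together with \eqref{left} this shows that $u$ is not constant, and \eqref{G3} yields
\begin{equation}\label{pos}
\sum_{i\in\Z}D_i(u)>0\ .
\end{equation}

(iii) {\it The state on the right and the value of $n$.} Let the constant $b$ be a limit point of $u_{\cdot+j}$ as $j\rightarrow+\infty$. Since $\FF_j(n,u)$ is independent of $j$, we have
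$$
f(b)-\sigma b=f(u_-)-\sigma u_-\ .
$$
By \eqref{E} and \eqref{pos}, $H_\sigma(b|u_-)<0$, so that $b\ne u_-$. Moreover, $\sigma<\mu_1(u_-)$ by \eqref{left} and $H_\sigma(b|u_+)\ge0$ by \eqref{DLF}. Lemma \ref{L1}(i) now gives $(b,\sigma)=(u_+,s)$. Hence $n=Ts$ and \eqref{P2} holds.

(iv) {\it Uniform convergence.} In view of (ii) it remains to show that $u^k_{j_k}\rightarrow u_+$ whenever $j_k\rightarrow+\infty$, and we may assume $j_k\le L_k$. As in (ii),
$$
\limsup_{k\rightarrow\infty}D_{i+j_k}(u^k)\le T\,\HH^{u_+}_J(n,u)\ ,
$$
and the right-hand side tends to $0$ as $J\rightarrow+\infty$. So every limit point of $u^k_{\cdot+j_k}$ is a constant $b$. Lemma \ref{L2} and \eqref{pos} give $f(b)-sb=f(u_-)-su_-$ and $H_s(b|u_-)<0$. Thus $b\ne u_-$, and $b=u_+$ by \eqref{H2} and the strict monotonicity of $\varsigma$.
\end{proof}

\begin{thm}\label{T1}
Suppose \eqref{G1}--\eqref{G3} and \eqref{inv}--\eqref{H3}. If $\lambda s=p/q$ with integers $p$ and $q\ge1$, then the shock $(u_-,u_+,s)$ has a discrete profile. That is, \eqref{P1}, \eqref{P2} has a solution $u\in K^\Z$.
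\end{thm}

\begin{proof}
The function $\pi$ is continuous on the continuum of Proposition \ref{cont}, and $0<\delta<|u_+-u_-|$. So for every $L$ there is a solution of \eqref{PL} with $\pi(u)=\delta$. Proposition \ref{limit} provides $u$ satisfying \eqref{P2} and $Q_{Ts}u=u$. Since $Ts=p$ is an integer, the latter equation is \eqref{P1}.
\end{proof}

The same fluxes also control the tails of a profile.

\begin{prop}\label{decay}
Suppose in addition that $s$ is not an eigenvalue of $f'(u_+)$ and that $F$ is Lipschitz continuous near $(u_-,\dots,u_-)$ and near $(u_+,\dots,u_+)$. Suppose also that $D_j(u)\ge c|u_j-u_{j-1}|^2$ for some $c>0$ whenever $u_{j-r},\dots,u_{j+r}$ are all close to $u_-$ or all close to $u_+$. Then every profile in $K^\Z$ converges exponentially fast to $u_\pm$.
\end{prop}

\begin{proof}
Choose $R$ such that $\FF_j(p,\cdot)$ and $\HH^w_j(p,\cdot)$ involve only the cells $|i-j|\le R$, and let $j$ be large. We have $\FF_j(p,u)=f(u_+)-su_+$, and $f'(u_+)-s$ is invertible. Comparing $\FF_j(p,u)$ with $\FF_j(p,u_j)=f(u_j)-su_j$ therefore gives
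$$
|u_j-u_+|\le C\sum_{|i-j|\le R}|u_i-u_{i-1}|\ .
$$
Next we sum \eqref{B2} with $w=u_+$ in two ways: over $i>j$ for $u$ itself, and over $i\le j$ for the sequence which equals $u$ on $|i-j|\le R$ and $u_+$ elsewhere. We obtain
$$
\sum_{i>j}D_i(u)\le T\,\HH^{u_+}_j(p,u)\le\sum_{|i-j|\le R}\eta(u_i|u_+)\le C\sum_{|i-j|\le2R}|u_i-u_{i-1}|^2\ .
$$
Hence $E_j:=\sum_{i>j}|u_i-u_{i-1}|^2$ satisfies $E_{j+2R}\le C(E_{j-2R-1}-E_{j+2R})$ and so decays geometrically. The argument at $-\infty$ is the same, since $s<\mu_1(u_-)$.
\end{proof}

For semi-discrete schemes there is no arithmetic condition on the speed.

\begin{cor}\label{semi}
Suppose \eqref{G1}--\eqref{G3} and \eqref{inv}--\eqref{H3} for some mesh ratio $\lambda_0$, and let $s\ne0$. Then there is $V\in C^1(\R,K)$ with $V(\pm\infty)=u_\pm$ such that $u_j(t):=V(j-st)$ solves
$$
\dot u_j+F_j(u)-F_{j-1}(u)=0\ ,\qquad j\in\Z\ .
$$
For $s=0$ a steady solution with these limits is given by Theorem \ref{T1}.
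\end{cor}

\begin{proof}
Let $D$ be the dissipation for $\lambda_0$. The scheme with $\lambda\le\lambda_0$ is a convex combination of the identity and the scheme with $\lambda_0$. So it satisfies the same assumptions with the same $F$ and $\Psi$, and its dissipation is at least $(\lambda/\lambda_0)D$. Apply Theorem \ref{T1} with $\lambda=1/(q|s|)$, $p=\operatorname{sign}s$, and $q$ large. By \eqref{P1}, the formula $V_q(j-pm/q):=(\G^mu)_j$ defines a function $V_q$ on $q^{-1}\Z$ with limits $u_\pm$.

Write $F[V](x):=F(V(x-r+1),\dots,V(x+r))$, and define $\Psi^w[V]$ and $D[V]$ accordingly. The scheme reads
$$
sq\,p\,\big(V_q(x)-V_q(x-p/q)\big)=F[V_q](x)-F[V_q](x-1)\ .
$$
Thus the $V_q$ are uniformly Lipschitz continuous. Translate $V_q$ so that $0$ is the first point with $|V_q-u_-|>\delta$. A subsequence converges locally uniformly to some $V$ with $|V-u_-|\le\delta$ on $(-\infty,0]$ and equality at $0$. Summing the scheme and its entropy inequality from $-\infty$ and letting $q\rightarrow\infty$, we find for $y\in\R$
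\begin{align}
\int_{y-1}^yF[V]\,\rd x-sV(y)&=f(u_-)-su_-\ ,\label{s1}\\
\int_{y-1}^y\Psi^{u_-}[V]\,\rd x-s\,\eta(V(y)|u_-)&\le-\frac1{\lambda_0}\int_{-\infty}^yD[V]\,\rd x\ .\label{s2}
\end{align}
By \eqref{s1}, $V$ is $C^1$ and yields a solution of the semi-discrete scheme. By \eqref{s2}, $D[V]$ is integrable.

A solution $W$ of \eqref{s1} with $D[W]\equiv0$ is $1$-periodic by \eqref{G3}. It is then constant by \eqref{s1}, and equal to $u_-$ or $u_+$ by \eqref{H2}. This applies to all limit points of the translates of $V$ at $\pm\infty$, so $V(-\infty)=u_-$. It also shows that $D[V]\not\equiv0$. Then \eqref{s2} excludes $u_-$ as a limit point at $+\infty$, and $V(+\infty)=u_+$.
\end{proof}

We now verify the assumptions in the standard example.

\begin{example}\label{ex}
Consider isentropic gas dynamics, with $u=(\varrho,\varrho v)$ and
$$
f(u)=\big(\varrho v,\varrho v^2+P\big)\ ,\qquad P=\kappa\varrho^\gamma\ ,\qquad \eta=\tfrac12\varrho v^2+e(\varrho)\ ,\qquad e(\varrho)=\frac{P}{\gamma-1}\ ,
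$$
where $\kappa>0$, $\gamma>1$, and $\Omega=\{\varrho>0\}$. The case $\gamma=2$ is the shallow water system. Let $c:=\sqrt{P'(\varrho)}$, so that $\mu_1=v-c$. Given a Lax shock $(u_-,u_+,s)$, choose $z_0<w_0$ such that $u_\pm$ belong to
$$
K:=\{0\}\cup\Big\{u\in\Omega\,;\,z_0\le v-\frac{2c}{\gamma-1}\ ,\ v+\frac{2c}{\gamma-1}\le w_0\Big\}\ .
$$
The set $K$ is compact and convex, and $\eta$ is strictly convex on it. Put
$$
\Lambda:=\sup_{K\cap\Omega}\,(|v|+c)\ .
$$
The schemes below respect the reflection $(x,v)\mapsto(-x,-v)$, so we may assume that the shock belongs to the first family.

With $M:=\varrho_-(v_--\sigma)$, the jump relations read
$$
M^2=\frac{P-P_-}{1/\varrho_--1/\varrho}\ ,\qquad v_--v=M\Big(\frac1{\varrho_-}-\frac1\varrho\Big)\ ,
$$
and the vacuum does not satisfy them. Since $P$ is a strictly convex function of $1/\varrho$, the quotient increases strictly with $\varrho$ and tends to $\varrho_-^2c_-^2$ as $\varrho\rightarrow\varrho_-$. Hence the jumps with $\sigma\le\mu_1(u_-)$ form a smooth curve parametrized by $\varrho>\varrho_-$, along which $\sigma$ decreases strictly. Moreover,
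$$
\eta(u_-|u)=\tfrac12\varrho_-(v_--v)^2+e(\varrho_-)-e(\varrho)-e'(\varrho)(\varrho_--\varrho)
$$
increases strictly along this curve. Thus \eqref{H1}--\eqref{H3} hold.

We recall the following classical facts (see \cite{DCL,Hoff}). For $a,b\in K$ the Riemann problem has a self-similar entropy solution $U(x/t)$ with values in $K$, made of Lax shocks, rarefaction waves, and possibly vacuum. It depends continuously on $(a,b)$ in $L_{1,loc}$, and $U(\xi)=a$ for $\xi<-\Lambda$, $U(\xi)=b$ for $\xi>\Lambda$. For $\alpha>\Lambda$, its mean over $(-\alpha,\alpha)$ is
$$
A(a,b):=\frac{a+b}2-\frac{f(b)-f(a)}{2\alpha}\in K\ ,
$$
and the entropy inequality gives
\begin{equation}\label{Rie}
\frac1{2\alpha}\int_{-\alpha}^\alpha\eta(U)\,\rd\xi\le B(a,b):=\frac{\eta(a)+\eta(b)}2-\frac{\psi(b)-\psi(a)}{2\alpha}\ .
\end{equation}
Put $d(a,b):=B(a,b)-\eta(A(a,b))\geq 0$. As $U$ takes each of the values $a$ and $b$ on an interval of length at least $\alpha-\Lambda$, Jensen's inequality shows that $d(a,b)>0$ for $a\ne b$. It also shows that $d(a,b)\ge c_0|a-b|^2$, with some $c_0>0$, near $u_\pm$.

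(a) {\it The modified Lax--Friedrichs scheme.} Let $\Lambda<\alpha<1/\lambda$ and
$$
F(a,b)=\frac{f(a)+f(b)}2-\frac\alpha2(b-a)\ ,\qquad \Psi(a,b)=\frac{\psi(a)+\psi(b)}2-\frac\alpha2\big(\eta(b)-\eta(a)\big)\ .
$$
With $A_j:=A(u_{j-1},u_{j+1})$ we have $(\G u)_j=(1-\lambda\alpha)u_j+\lambda\alpha A_j\in K$ and
$$
D_j(u)=\lambda\alpha\,d(u_{j-1},u_{j+1})+\Big[(1-\lambda\alpha)\eta(u_j)+\lambda\alpha\,\eta(A_j)-\eta\big((\G u)_j\big)\Big]\ .
$$
Both terms are nonnegative, and they vanish only if $u_{j-1}=u_{j+1}=u_j$. Near $u_\pm$ their sum controls $|u_{j+1}-u_{j-1}|^2+|A_j-u_j|^2$, and thus $|u_j-u_{j-1}|^2$. So Theorem \ref{T1} and Proposition \ref{decay} apply.

(b) {\it The Lax--Friedrichs scheme.} This is the case $\alpha=1/\lambda>\Lambda$. The iterates $u^m:=\G^mu$ obey $u_j^{m+1}=A(u^m_{j-1},u^m_{j+1})$, so the grid splits according to the parity of $j+m$. On the even part, $y_i^m:=u^m_{2i-m}$ satisfies $y_i^{m+1}=A(y^m_{i-1},y^m_i)$. This is the upwind scheme with mesh ratio $\lambda/2$ for the flux $f(u)+u/\lambda$. With the entropy flux $\psi+\eta/\lambda$ its dissipation is $d(y_{i-1},y_i)$. Adding $u/\lambda$ to the flux preserves \eqref{H1}--\eqref{H3}, with $s$ replaced by $s+1/\lambda$. So Theorem \ref{T1} and Proposition \ref{decay} apply to $y$.

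If $p+q$ is even, we obtain $y$ with $y^{m+q}_{i+(p+q)/2}=y^m_i$. This means $u^{m+q}_{j+p}=u^m_j$ on the even part, and we set $u^m_j:=u^m_{j+1}$ on the odd part. If $p+q$ is odd, we solve on the even part with $(2p,2q)$ in place of $(p,q)$ and set $u^m_j:=u^{m+q}_{j+p}$ on the odd part. In both cases $u^0$ solves \eqref{P1}, \eqref{P2}.

(c) {\it Godunov's scheme.} Let $F(a,b)=f(U(0))$ and $\alpha:=1/(2\lambda)>\Lambda$. The means of $U$ over $(-\alpha,0)$ and $(0,\alpha)$ are
$$
A^-(a,b)=a-2\lambda\big(F(a,b)-f(a)\big)\ ,\qquad A^+(a,b)=b+2\lambda\big(F(a,b)-f(b)\big)\ .
$$
Hence $F$ is continuous, and $(\G u)_j=\frac12A^+(u_{j-1},u_j)+\frac12A^-(u_j,u_{j+1})\in K$. Define the continuous entropy flux
$$
\Psi(a,b):=\psi(a)+\frac{\eta(a)-\eta(A^-(a,b))}{2\lambda}\ .
$$
Convexity of $\eta$ gives $D_j(u)\ge\tilde d(u_{j-1},u_j)$, where $\tilde d:=B-\frac12\eta(A^-)-\frac12\eta(A^+)$. By \eqref{Rie}, $\tilde d\ge0$. If $\tilde d(a,b)=0$, then $U=a$ on $(-\alpha,0)$, $U=b$ on $(0,\alpha)$, and equality holds in \eqref{Rie}. A Lax shock dissipates entropy strictly by Lemma \ref{L1}(i), so $a=b$. Thus Theorem \ref{T1} applies.
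\end{example}

We have shown the following.

\begin{prop}\label{gas}
Let $(u_-,u_+,s)$ be a Lax shock of isentropic gas dynamics, of any strength, and let $\lambda s=p/q$. Then \eqref{P1}, \eqref{P2} has a solution with values in $K$ for the Lax--Friedrichs scheme if $\lambda\Lambda<1$, for the modified Lax--Friedrichs scheme if $\Lambda<\alpha<1/\lambda$, and for Godunov's scheme if $2\lambda\Lambda<1$. In the first two cases the convergence in \eqref{P2} is exponential.
\end{prop}

The restrictions on $\lambda$ are the usual CFL conditions for the region $K$.

\section{A Global Alternative without Invariant Regions}\label{Sec3}

We now give up \eqref{inv} and keep only the general assumptions, with $K\subset\Omega$. We fix $s$ with $\lambda s=p/q$ and consider a family of shocks of this speed issuing from a constant state. More precisely, we suppose that
\begin{equation}\label{F1}
u_\pm(\cdot)\in C\big([0,1],\operatorname{int}K\big)\ ,\qquad u_-(0)=u_+(0)=:\bar u\ ,
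\end{equation}
and that
\begin{equation}\label{F2}
\begin{aligned}
&u_-(t)\ \text{satisfies \eqref{H1}, \eqref{H2} for}\ t\in[0,1]\ ,\\
&(u_-(t),u_+(t),s)\ \text{satisfies \eqref{H3} for}\ t\in(0,1]\ .
\end{aligned}
\end{equation}
We say that a sequence $u$ {\it stays in $K$} if $\G^mu\in K^\Z$ for $0\le m\le q$. It {\it touches $\partial K$} if, in addition, one of these iterates takes a value in $\partial K$. The sequences staying in $K$ form a compact set which is invariant under translations and contains the constants in $K$. In Lemma \ref{L2} and Proposition \ref{limit}, assumption \eqref{inv} served only to keep the iterates in $K$. Both results therefore remain true for solutions of \eqref{PL} that stay in $K$.

\begin{thm}\label{T2}
Suppose \eqref{G1}--\eqref{G3}, \eqref{F1}, and \eqref{F2}. Then at least one of the following holds:
\begin{itemize}
\item[(i)] for every $t\in(0,1]$, the shock $(u_-(t),u_+(t),s)$ has a discrete profile that stays in $K$;
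\item[(ii)] for some $t\in(0,1]$, this shock has a discrete profile that touches $\partial K$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Pi:\Omega\rightarrow K$ be the radial retraction with center $\bar u$, and let $\tilde\G:=\Pi\circ\G$, where $\Pi$ acts in each cell. Define $Q_n$, $\FF_j$, and $\HH^w_j$ with $\tilde\G$ in place of $\G$, and keep $D_j$ as in \eqref{G2}. Then \eqref{cons} and Proposition \ref{cont} remain true. The identity \eqref{B1} holds at each cell $j$ in which $\Pi$ changes nothing during the $q$ steps. Call $u$ {\it interior} if $\tilde\G^mu$ has values in $\operatorname{int}K$ for $0\le m\le q$. In that case $\tilde\G^mu=\G^mu$. Consequently, a limit of interior sequences stays in $K$.

Given $t_0\in(0,1)$, continuity and compactness allow us to choose one $\delta$ for which Lemma \ref{L1}(ii) holds for all $t\in[t_0,1]$, with $\sigma_1$ depending on $t$. A solution of \eqref{PL} for $\tilde\G$ with boundary values $u_\pm(t)$ is called {\it normalized} if $\pi(u)=\delta$.

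{\it Step 1.} We claim that, if $t_0$ is sufficiently small and $L\geq L_0(t_0)$, all normalized solutions with $t=t_0$ are interior.

For $w$ near $\bar u$ we have $\eta(\bar u|w)\le\min_{\partial K}\eta(\cdot|w)$. Convexity along rays from $\bar u$ then gives $\eta(\Pi a|w)\le\eta(a|w)$ for $a\in\Omega$. So, for small $t_0$, inequality \eqref{B2} holds with $w=u_\pm(t_0)$, and hence so does \eqref{E}. The proof of \eqref{left} used only \eqref{E}, \eqref{G3}, \eqref{cons}, and the normalization. It thus shows that $n/T<\mu_1(u_-(t_0))$ for all normalized solutions with $L$ large.

If the claim fails, we therefore find $t_k\rightarrow0$ and solutions $(n_k,u^k)$ on grids of size $L_k$ which are not interior, satisfy \eqref{E}, and have $n_k/T\rightarrow\sigma\le\mu_1(\bar u)$. By \eqref{E},
$$
\sum_{i\in\Z}D_i(u^k)\le T\Big(\HH_0^{u_+(t_k)}(n_k,u^k)-\HH_0^{u_-(t_k)}(n_k,u^k)\Big)\longrightarrow0\ .
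$$
Hence all limit points of arbitrary translates of $u^k$ are constant. It follows that $u^k_{j+1}-u^k_j\rightarrow0$ and $(\tilde\G^mu^k)_j-u^k_j\rightarrow0$, uniformly in $j\in\Z$ and $m\le q$.

Fix $\varepsilon>0$ such that the closed ball of radius $2\varepsilon$ about $\bar u$ lies in $\operatorname{int}K$. As $u^k$ is not interior, for large $k$ there is a first index $j_k$ with $|u^k_{j_k}-\bar u|>\varepsilon$, and $|j_k|\le L_k$. Along a subsequence, $u^k_{j_k}\rightarrow b$ with $|b-\bar u|=\varepsilon$. For large $k$ the retraction changes nothing in the cells $j\le j_k$, so that $\FF_{j_k}(n_k,u^k)=\FF_{-L_k-1}(n_k,u^k)$. In the limit this equality and the second inequality in \eqref{E} give
$$
f(b)-\sigma b=f(\bar u)-\sigma\bar u\ ,\qquad H_\sigma(b|\bar u)\ge0\ .
$$
This contradicts the first assertion of Lemma \ref{L1}(i), which requires only \eqref{H1} and \eqref{H2} at $\bar u$. The claim is proved.

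{\it Step 2.} Fix such a $t_0$ and let $L\ge L_0(t_0)$. Let $\chi:\R\rightarrow[-N,N]$ be the nearest point projection. For $t\in[t_0,1]$ consider the self-map
$$
(n,u)\longmapsto\Big(\chi\big(n+\delta-\pi(u)\big)\,,\ \big((Q_nu)_j\big)_{|j|\le L}\Big)
$$
of $[-N,N]\times K^{2L+1}$, where $u$ is extended by $u_\pm(t)$. By Proposition \ref{cont} it has no fixed point with $n=\pm N$. Its fixed points are therefore normalized solutions. Browder's theorem gives a continuum $\mathfrak C_L$ of normalized solutions $(t,n,u)$ meeting both $t=t_0$ and $t=1$. The interior elements form a relatively open subset of $\mathfrak C_L$, which is nonempty by Step 1. Since $\mathfrak C_L$ is connected, either all its elements are interior, or one of them is a limit of interior elements without being interior. Such an element touches $\partial K$.

{\it Step 3.} Suppose that the second case occurs for infinitely many $L$. Along a subsequence the corresponding parameters converge to some $t\in[t_0,1]$. By Proposition \ref{limit} the solutions converge uniformly to a profile $u$ of the shock $(u_-(t),u_+(t),s)$, and $u$ stays in $K$. Their first $q$ iterates converge uniformly as well, so
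$$
\inf_{j\in\Z,\ 0\le m\le q}\operatorname{dist}\big((\G^mu)_j,\partial K\big)=0\ .
$$
The infimum is attained because $u_\pm(t)\in\operatorname{int}K$. Thus (ii) holds.

Otherwise, for all large $L$ and each $t\in[t_0,1]$ there is an interior normalized solution, and Proposition \ref{limit} yields a profile staying in $K$. Since $t_0$ can be taken arbitrarily small, (i) holds whenever (ii) fails.
\end{proof}

\begin{rems}
(a) Theorem \ref{T2} applies to every Lax shock of the full Euler equations for a polytropic gas with $\lambda s=p/q$, and to the scheme of Example \ref{ex}(a). Here $K$ may be any compact convex subset of the state space whose interior contains the family of shocks described below, provided that $\alpha<1/\lambda$ exceeds the modulus of all wave speeds in Riemann problems with data in $K$. So the only obstruction to continuing profiles up to an arbitrary Mach number is that they might reach the boundary of each set on which this CFL condition is available.

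\begin{proof}
Let $\theta$ be the temperature, $P=\varrho\theta$, and $\eta=\varrho\log\varrho-(\gamma-1)^{-1}\varrho\log\theta$. The verification of \eqref{G1}--\eqref{G3} in Example \ref{ex}(a) is unchanged, except that now $A(a,b)\in\Omega$. By reflection it suffices to consider the first family. The jumps with $\sigma\le v_--c_-$ form the classical shock curve, parametrized by the Mach number $(v_--\sigma)/c_->1$, and $\varrho$, $P$, and $\theta$ increase strictly along it. With $\varphi(x):=x-1-\log x$ we have on this curve
$$
\frac{\eta(u_-|u)}{\varrho_-}=\varphi\Big(\frac{\varrho}{\varrho_-}\Big)+\frac1{\gamma-1}\,\varphi\Big(\frac{\theta_-}\theta\Big)+\frac12\Big(1-\frac{P_-}P\Big)\Big(\frac\varrho{\varrho_-}-1\Big)\ ,
$$
where the last term is $(v-v_-)^2/(2\theta)$. Each term increases, so \eqref{H1} and \eqref{H2} hold. A family as in \eqref{F1}, \eqref{F2} is obtained by keeping $\varrho_-$, $\theta_-$, and $s$ fixed and raising $v_-$ from $s+c_-$ to its given value.
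\end{proof}

(b) Under the assumptions of Theorem \ref{T1} there are uncountably many profiles, no two of which are related by translations in space and time.

\begin{proof}
Lemma \ref{L1}(ii) remains true if $\delta$ is decreased. So Proposition \ref{limit} gives a profile with $\pi(u)=\delta'$ for each $\delta'\in(0,\delta]$, whereas $\pi$ takes only countably many values on the translates of one profile.
\end{proof}

(c) Rationality of $\lambda s$ entered the proof of Theorem \ref{T1} only in the last line. For any speed and any $q$ we obtain $u$ with \eqref{P2} and $u=\I_{q\lambda s}\G^qu$, that is, a travelling wave of the scheme combined with one linear interpolation every $q$ steps. We have no bound on the width of this wave that is uniform in $q$, and the existence of strong profiles for irrational $\lambda s$ remains open. Profiles are known to depend on the speed in a delicate way; see \cite{BBJ,Serre}.
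\end{rems}

\end{document}
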